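\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\bC}{\mathbb C}
\newcommand{\bR}{\mathbb R}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\bV}{\mathbb V}
\newcommand{\bW}{\mathbb W}
\newcommand{\bE}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\GL}{\mathrm{GL}_2^+(\bR)}
\newcommand{\wC}{\widehat C}
\newcommand{\vom}{\vec\omega}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\rank}{\operatorname{rank}}

\begin{document}

\title[The classification of totally geodesic subvarieties]
{The classification of totally geodesic subvarieties and a new affine
invariant submanifold of REL zero}
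\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the subvarieties of $\cM_{g,n}$ of dimension at least two that
are totally geodesic for the Teichm\"uller metric. In dimension at least
three, all of them arise from moduli spaces by covering constructions. In
dimension two there are exactly four exceptions up to covers. Three are the
surfaces of Eskin, McMullen, Mukamel and Wright. The fourth is new. It lies
in $\cM_{3,4}$ and is governed by the Weyl group of type~$F_4$. As an
application, we obtain a new affine invariant submanifold of REL zero and
infinitely many primitive Teichm\"uller curves in genus~$13$.
\end{abstract}

\maketitle
\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

An Abelian or quadratic differential on a compact Riemann surface defines a
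flat metric with cone points, and $\GL$ acts on each stratum of such
differentials by deforming the flat charts. Every orbit closure is an
algebraic variety defined by real linear equations in period coordinates
\cite{EM,EMM,FilB}, and is called an \emph{affine invariant submanifold}. Its
absolute periods vary in a space of even dimension $2\rho$. The integer
$\rho$ is its \emph{rank}, and it has \emph{REL zero} if its dimension
equals~$2\rho$.

In REL zero the dynamical invariants are well understood. Chen, Goujard and
M\"oller \cite{CGM} express the area Siegel--Veech constant and the sum of
Lyapunov exponents of any such submanifold by intersection numbers. Much less
is known about which submanifolds exist. In rank at least two, the known
examples are strata, a few sporadic loci of rank two \cite{MMW,EMMW,DRW}, and
loci of covers of these. The sporadic loci disproved a conjecture of
Mirzakhani. Whether such exceptions exist in rank at least three is a central
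question of the subject (see \cite{AWhigh}).

We solve the classification problem for the submanifolds that come from
totally geodesic subvarieties. Let us first fix the terminology.

An irreducible closed subvariety $V\subset\cM_{g,n}$ is \emph{totally
geodesic} if it contains every Teichm\"uller disc that is tangent to it at a
smooth point. For such a point $C$, let $Q_V(C)$ be the set of quadratic
differentials that generate these discs, together with zero. If
$\dim V=\rho$, these differentials sweep out an affine invariant submanifold
of rank $\rho$ and REL zero \cite{Wri}. We call $V$ a \emph{cover} of a
totally geodesic subvariety $V'$ if a generic $C\in V$ has a map
$h\colon C\to C'$ to a generic curve of $V'$ with $Q_V(C)=h^*Q_{V'}(C')$. The
discs in $V$ through $C$ are then the pullbacks of the discs in $V'$ through
$C'$, so this is the usual covering construction. We call $V$
\emph{primitive} if every such $h$ has degree one.

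\begin{theorem}\label{thm:main}
Let $V\subset\cM_{g,n}$ be a totally geodesic subvariety.
\begin{itemize}
\item[(i)] If $\dim V\geq3$, then $V$ is a cover of a moduli space
$\cM_{g',n'}$.
\item[(ii)] If $\dim V=2$, then $V$ is a cover of a moduli space or of one of
four primitive surfaces
\[
V_{I_2(6)}\subset\cM_{1,3},\quad V_{I_2(8)}\subset\cM_{1,4},\quad
V_{I_2(10)}\subset\cM_{2,1},\quad V_{F_4}\subset\cM_{3,4}.
\]
\end{itemize}
\end{theorem}

Each surface is labeled by a finite reflection group that we attach to it.
The first is the flex locus of \cite{MMW}, which underlies the gothic locus.
The next two were found in \cite{EMMW}. The last one is new, and we can write
it down. For parameters $u,v\in\bC$ and a variable $z$, set
\begin{equation}\label{eq:data}
\begin{gathered}
y=\frac{z^3+2}{3z},\qquad \varphi=yz^2-2z,\\
\Delta_1=y^3-1,\qquad
\Delta_2=\tfrac18\bigl(y^4+6uy^2-4y-3u^2+v(y^3-1)\bigr),
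\end{gathered}
\end{equation}
and
\begin{equation}\label{eq:sigma}
\begin{aligned}
\sigma_1&=y^3-3uy+2,&
\sigma_3&=\tfrac16\Delta_2\bigl(\sigma_1\varphi-24y^2+8u(1+2y^3)\bigr),\\
\sigma_2&=\tfrac14\sigma_1^2+\Delta_2(\varphi-2y^2),\quad&
\sigma_4&=\Delta_2^2\,\frac{(z^3+8)^3}{324z}.
\end{aligned}
\end{equation}

\begin{theorem}\label{thm:F4}
For generic $(u,v)$, the smooth projective model $C$ of
\begin{equation}\label{eq:quartic}
t^4-\sigma_1t^3+\sigma_2t^2-\sigma_3t+\sigma_4=0
\end{equation}
is a connected curve of genus three. The generic member of the pencil
\begin{equation}\label{eq:pencil}
q=\frac{p(y)\,t\,dy^2}{\Delta_1\Delta_2},\qquad \deg p\leq1,
\end{equation}
has twelve simple zeros and four simple poles. The curves $C$, marked at these
poles, are dense in a primitive totally geodesic surface
$V_{F_4}\subset\cM_{3,4}$.
\end{theorem}

To our knowledge, infinite series of primitive Teichm\"uller curves were known
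only in genus two, three and four (see the survey \cite{McM}). The new surface
gives a series in higher genus.

\begin{cor}\label{cor:curves}
The canonical double covers of the differentials \eqref{eq:pencil} are dense
in an affine invariant submanifold of $\Omega\cM_{13}(2^{12})$ of rank two and
REL zero, defined over $\bQ$. It contains infinitely many primitive
Teichm\"uller curves.
\end{cor}

Theorem~\ref{thm:main} also answers the question above for the principal
strata of quadratic differentials, where all zeros and poles are simple.

\begin{cor}\label{cor:principal}
Let $\cN$ be an affine invariant submanifold of rank at least two in a
principal stratum of quadratic differentials. Then $\cN$ is a locus of covers
of a stratum, or it has rank two and is a locus of covers of one of the four
loci given by Theorem~\ref{thm:main}\,{\rm(ii)}.
\end{cor}

Several results toward Theorem~\ref{thm:main} were known. Wright \cite{Wri}
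proved that a totally geodesic complex submanifold of Teichm\"uller space of
dimension at least two covers a subvariety, and that each $\cM_{g,n}$ contains
only finitely many of these. In particular, our theorem classifies those
submanifolds too. Benirschke and Serv\'an \cite{BS} showed that isometric
embeddings of Teichm\"uller spaces of dimension at least two are covering
constructions. Arana-Herrera and Wright \cite{AHW} described the boundary of a
totally geodesic subvariety. Closest to our approach, Benirschke \cite{Ben}
used a linear system on the generic curve of $V$ to bound $\dim V$ and to treat
strata with at most two zeros. In the opposite direction, \cite{EMMW} and
\cite{AWHH} construct orbit closures from families of branched covers and
representations of their monodromy groups.

The proof of Theorem~\ref{thm:main} runs as follows. The linear system
$Q_V(C)$ maps $C$ onto a curve $Y$, and total geodesy gives an orthogonality
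relation in the $L^1$-norm on $C$. We first show that this relation holds on
each fiber over $Y$ separately. This step is a variant of Rudin's
equimeasurability theorem \cite{Rud}, which Markovic \cite{Mar} brought into
Teichm\"uller theory. It follows that the branches of $\sqrt q$, for
$q\in Q_V(C)$, span an irreducible local system on $Y$ whose holomorphic forms
are all proportional. If $\dim V\geq3$, a residue argument shows that this
local system has rank one. If $\dim V=2$, a count of periods shows that its
monodromy is generated by reflections. A count of zeros then leaves four
reflection groups, and for each of them we solve for the family.

The first step needs a linear space of differentials on a fixed curve. A
general affine invariant submanifold with zeros of higher order has no such
space, and we do not settle Mirzakhani's question for those. The formula of
\cite{CGM} applies to the new locus, but we do not evaluate it here.

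The sections follow this outline. Section~\ref{sec:background} collects the
facts we use about affine invariant submanifolds and totally geodesic
subvarieties. Section~\ref{sec:local} constructs the local system and treats
dimension at least three. Section~\ref{sec:reflection} determines the possible
reflection groups. Section~\ref{sec:equations} derives the equations and
proves Theorem~\ref{thm:main} and Corollary~\ref{cor:principal}.
Section~\ref{sec:example} verifies the new example, proving
Theorem~\ref{thm:F4} and Corollary~\ref{cor:curves}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Affine invariant submanifolds and totally geodesic subvarieties}
\label{sec:background}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\subsection{Affine invariant submanifolds}
We pass to finite covers of moduli spaces whenever this removes orbifold
points. For a pointed curve $C\in\cM_{g,n}$, let $Q(C)$ be the space of
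quadratic differentials with at most simple poles at the marked points and no
other poles. It is the cotangent space of $\cM_{g,n}$ at $C$, with norm
$\|q\|=\int_C|q|$. A nonzero $q\in Q(C)$ has a canonical double cover $\wC$,
which is disconnected if $q$ is a square. It carries an involution $\iota$ and
an anti-invariant holomorphic one-form $\omega$ with $\omega^2=q$. If $\beta$
is any anti-invariant holomorphic one-form on $\wC$, then
$\beta\omega\in Q(C)$.

We use three standard facts.
\begin{itemize}
\item[(A1)] The periods of $\omega$, relative to the points over the zeros of
$q$ and over the marked points, are local coordinates on the stratum of $q$.
By analytic continuation, an irreducible closed subvariety of a stratum that
agrees near one point with a linear subspace defined over $\bR$ is
$\GL$-invariant.
\item[(A2)] A closed $\GL$-invariant subset of a stratum is a finite union of
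affine invariant submanifolds \cite{EMM}, and these are algebraic \cite{FilB}.
\item[(A3)] The tangent space of an affine invariant submanifold maps onto a
Hodge substructure of $H^1(\wC,\bC)$ \cite{FilA}.
\end{itemize}

\subsection{The cotangent space of a totally geodesic subvariety}
The Teichm\"uller disc generated by $q$ is tangent to the class of the
Beltrami differential $\bar q/|q|$. The norm on $Q(C)$ is strictly convex and
differentiable away from zero, and
\[
\tau\colon Q(C)\longrightarrow T_C\cM_{g,n},\qquad
q\longmapsto\|q\|\cdot[\bar q/|q|]
\]
is a homeomorphism. Let $V$ be totally geodesic and let $C$ be a smooth point
of $V$. Then $Q_V=Q_V(C)$ equals $\tau^{-1}(T_CV)$. Write
$Q_V^\perp\subset Q(C)$ for the conormal space of $V$. A nonzero $q$ lies in
$Q_V$ if and only if
\begin{equation}\label{eq:orth}
\int_C q'\,\frac{\bar q}{|q|}=0\qquad\text{for all }q'\in Q_V^\perp.
\end{equation}
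The next statement is known (see \cite{Wri,BS,AHW}). We recall the argument.

\begin{prop}\label{prop:linear}
The sets $Q_V(C)$ form an algebraic vector bundle over the smooth locus of
$V$, and $Q(C)=Q_V\oplus Q_V^\perp$.
\end{prop}

\begin{proof}
Condition \eqref{eq:orth} says that $q$ minimizes the norm on $q+Q_V^\perp$.
Hence $Q_V\to Q(C)/Q_V^\perp$ is bijective, and its inverse is continuous and
commutes with scalars. The differentials whose discs lie in $V$ form a closed
invariant set, which is algebraic by (A2). So the inverse has an algebraic
graph. It is therefore holomorphic, and being homogeneous of degree one it is
linear.
\end{proof}

We recognize totally geodesic subvarieties by a dimension count, as in
\cite{MMW}.

\begin{lemma}\label{le:criterion}
Let $\cN$ be an affine invariant submanifold of dimension $2\rho$ in a stratum
of quadratic differentials, and let $V$ be the closure of its image in
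$\cM_{g,n}$. If the generic fiber of $\cN\to V$ has dimension at least $\rho$,
then $V$ is totally geodesic of dimension $\rho$. For generic $C$, the fiber
over $C$ is dense in $Q_V(C)$.
\end{lemma}

\begin{proof}
Let $\cN_C\subset Q(C)$ be the closure of a generic fiber. Invariance gives
$\tau(\cN_C)\subset T_CV$, so $\rho\leq\dim\cN_C\leq\dim V\leq\rho$. Thus
$\tau(\cN_C)$ is a closed subset of $T_CV\cong\bR^{2\rho}$ with nonzero
Borel--Moore homology in degree $2\rho$, which forces $\tau(\cN_C)=T_CV$.
Hence $V$ contains all discs tangent to it at generic points. The other smooth
points follow by continuity.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The local system of a totally geodesic subvariety}\label{sec:local}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Fix a totally geodesic subvariety $V$ of dimension $\rho\geq2$ and a generic
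curve $C\in V$. The linear system $Q_V$ maps $C$ to $\bP^{\rho-1}$. Let $Y$ be
the normalization of the image, and let $\pi\colon C\to Y$ be the induced map,
of degree~$d$. The ratio of two elements of $Q_V$ is a function on $Y$.

Since $C$ is generic, the covers $\pi$, together with the marked points and
the base points of $Q_V$, form a topologically trivial family near $C$. So
every vector in $T_CV$ is represented by the pullback of a Beltrami
differential on $Y$. In particular,
\begin{equation}\label{eq:trace}
\text{every $q'\in Q(C)$ whose trace to $Y$ vanishes lies in $Q_V^\perp$.}
\end{equation}

\subsection{Orthogonality on the fibers}
For $q\neq0$, the expression $q'\bar q/|q|$ is a finite complex measure on $C$
without atoms.

\begin{lemma}\label{le:fibers}
If $q\in Q_V\setminus\{0\}$ and $q'\in Q_V^\perp$, then
$\pi_*(q'\bar q/|q|)=0$.
\end{lemma}

\begin{proof}
Put $\theta=q'\bar q/|q|$. Complete $q$ to a basis $q,q_1,\dots,q_{\rho-1}$ of
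$Q_V$, and let $f=(q_1/q,\dots,q_{\rho-1}/q)$. For a nonzero complex linear
form $\lambda$ on $\bC^{\rho-1}$, consider the measure
$\theta_\lambda=(\lambda\circ f)_*\theta$ on $\bC$. For each $c\in\bC$, the
differential $(c-\lambda\circ f)q$ is a nonzero element of $Q_V$. Applying
\eqref{eq:orth} to it gives
\[
(k*\theta_\lambda)(c)=0,\qquad\text{where }k(w)=\bar w/|w|.
\]
Away from the origin, the Fourier transform of $k=2\partial_w|w|$ is a nonzero
multiple of $\bar\zeta/|\zeta|^3$. Hence every Schwartz function whose Fourier
transform has compact support in $\bC\setminus\{0\}$ has the form $k*\chi$
with $\chi$ Schwartz, and so its convolution with $\theta_\lambda$ vanishes.
The Fourier transform of $\theta_\lambda$ is continuous, so $\theta_\lambda=0$.

Every real linear form on $\bC^{\rho-1}$ factors through some $\lambda$. Thus
the Fourier transform of $f_*\theta$ vanishes, and $f_*\theta=0$. Finally, $f$
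is the composition of $\pi$ with a map that is injective outside a finite set.
\end{proof}

\subsection{The local system}
Fix a nonzero $q\in Q_V$, with double cover $(\wC,\omega)$. Outside a finite
subset of $Y$, the $\iota$-odd functions on the fibers of $\wC\to Y$ form a
local system $\bE$ of rank $d$. It has finite monodromy, a real structure and
an invariant Hermitian product. An anti-invariant meromorphic one-form $\beta$
on $\wC$ is the same as a meromorphic $\bE$-valued one-form on $Y$. For a local
subsystem $\bW\subset\bE$, let $\beta_\bW$ be the orthogonal projection of
$\beta$ to $\bW$. A meromorphic one-form is holomorphic exactly where it is
locally square integrable. So $\beta_\bW$ is holomorphic on $\wC$ if $\beta$
is.

Let $\bV\subset\bE$ be the smallest local subsystem in which $\omega$ takes its
values, and let $r$ be its rank. Replacing $q$ by another nonzero $q_1\in Q_V$
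twists $\bV$ by the rank one system of $\sqrt{q_1/q}$. In particular, $r$ does
not depend on $q$.

\begin{prop}\label{prop:key}
The local system $\bV$ has the following properties.
\begin{itemize}
\item[(i)] For every $q'\in Q(C)$, the form $(q'/\omega)_\bV$ lies in
$Q_V/\omega$. In particular, it is the product of $\omega$ and a function
on~$Y$.
\item[(ii)] It is irreducible and defined over $\bR$.
\item[(iii)] If $q\in Q_V$ is generic, then $\wC$ is connected, and
$Q_V/\omega$ is the space of all holomorphic $\bV$-valued forms.
\end{itemize}
\end{prop}

\begin{proof}
If $q'\in Q_V$, then $q'/\omega=(q'/q)\,\omega$ takes values in $\bV$. By
Proposition~\ref{prop:linear}, for (i) it remains to show that
$(q'/\omega)_\bV=0$ when $q'\in Q_V^\perp$. Over a small disc in $Y$ with
coordinate $y$, write $\omega=a(y)\,dy$ and $q'/\omega=b(y)\,dy$, with
holomorphic vector-valued functions $a$ and $b$. Since
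$q'\bar q/|q|=(q'/\omega)\,\bar\omega$, Lemma~\ref{le:fibers} says that $b(y)$
is orthogonal to $a(y)$. The Hermitian product of $b(y)$ and $a(y')$ is
holomorphic in $y$ and antiholomorphic in $y'$. It vanishes for $y=y'$, hence
identically. The vectors $a(y')$ span $\bV$, which proves (i).

If $\beta$ is holomorphic and $\bV$-valued, then (i) applied to $\beta\omega$
shows that $\beta\in Q_V/\omega$. Let $\bW\subsetneq\bV$ be a subsystem. Then
$\omega_\bW$ is a multiple of $\omega$ by a function on $Y$. It must vanish,
because $\omega$ does not take its values in $\bW$. So $\omega$ takes its
values in the complement of $\bW$, and $\bW=0$. Hence $\bV$ is irreducible.

Next let $\beta$ be the projection of $\omega$ to the orthogonal complement of
$\overline\bV$. The trace of $\beta\omega$ to $Y$ is a multiple of the
Hermitian product of $\beta$ and $\bar\omega$, so it vanishes. By
\eqref{eq:trace} and \eqref{eq:orth}, $\beta$ is orthogonal to $\omega$ in
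$L^2(\wC)$. Since $\beta$ is an orthogonal projection of $\omega$, it is zero.
Thus $\bV\subset\overline\bV$, which proves (ii).

For generic $q$, the zeros of the moving part of the linear system are simple
zeros of $q$. So $\wC$ is connected. For $q'\in Q_V$, the function $q'/q$ has
poles only at these points. On $\wC$ they have order at most two, and $\omega$
has double zeros there. Hence $q'/\omega$ is holomorphic, which proves (iii).
\end{proof}

As $(C,q)$ moves in a topologically trivial family, the subsystem
$\bV\subset\bE$ varies holomorphically and is real. It is therefore locally
constant.

\subsection{The primitive model}\label{sec:primitive}
Let $C'$ be the curve whose function field is generated over $\bC(Y)$ by the
ratio of $q$ and a meromorphic quadratic differential on $Y$. It does not
depend on these choices, and $Q_V$ is pulled back by a map $h\colon C\to C'$.
We mark $C'$ at the poles of a generic element of $Q_V$.

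A preimage of a marked point of $C'$ is either a ramification point of $h$ or
a pole of $q$. Hence $h^*Q(C')\subset Q(C)$. The local system of odd functions
for $C'$ embeds in $\bE$ by a similarity, and its image contains $\bV$. So
Proposition~\ref{prop:key} also holds for $C'$. A vector in $T_CV$ that induces
the trivial deformation of the pointed curve $C'$ pairs trivially with $Q_V$,
so it is zero. Thus $C'$ moves in a family of dimension~$\rho$.

We need only these two properties, so \emph{from now on we replace $C$ by
$C'$.} If $r=d$, then $\bV=\bE$, and Proposition~\ref{prop:key}\,(i) gives
$Q(C)=Q_V$. This proves:
\begin{equation}\label{eq:trivial}
\text{if $r=d$, then $V$ is a cover of a moduli space.}
\end{equation}

Let $E$ be the Euclidean space of real points of a fiber of $\bV$, and let
$W\subset\mathrm O(E)$ be the monodromy group. We extend the scalar product
$\langle\cdot,\cdot\rangle$ bilinearly to $E\otimes\bC$. We write $\vom$ for
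$\omega$ viewed as a multivalued form on $Y$ with values in $E\otimes\bC$. On
each sheet of $\wC\to Y$ we have $\omega=\langle\ell,\vom\rangle$ for a nonzero
vector $\ell\in E$. By the construction of $C'$, different sheets carry
different germs of $\omega$. So the sheets are identified with a $W$-invariant
set $\Phi\subset E$ of $2d$ vectors, on which $\iota$ acts by $-1$. If $\beta$
has branches $\beta_\ell$, then
\begin{equation}\label{eq:projection}
\beta_\bV=\text{const}\cdot\sum_{\ell\in\Phi}\beta_\ell\,\ell.
\end{equation}
For generic $q$, the set $\Phi$ is a single $W$-orbit. In particular, $r=1$
implies $d=1$.

\subsection{Dimension at least three}

\begin{prop}\label{prop:three}
If $\rho\geq3$, then $r=d=1$.
\end{prop}

\begin{proof}
Let $y_0\in Y$ be generic. The orders of vanishing of the linear system at
$y_0$ are $0,1,\dots,\rho-1$. So we can choose $q\in Q_V$ with a double zero at
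every point over $y_0$. Then $\wC\to Y$ is unramified over $y_0$, and $\omega$
vanishes on that fiber.

Suppose $r\geq2$. Being irreducible, $\bV$ is orthogonal to every constant
subsystem. Hence each $e\in\bV_{y_0}$, viewed as a function on the fiber over
$y_0$, has sum zero on each component of $\wC$. So there is an anti-invariant
form $\beta$ on $\wC$ with at most simple poles over $y_0$, no other poles,
and residues given by $e$. We have $\beta\omega\in Q(C)$, and $\beta_\bV$ has
residue $e$. By Proposition~\ref{prop:key}\,(i), $e$ is proportional to the
leading coefficient of $\vom$ at $y_0$. As $e$ was arbitrary, this contradicts
$r\geq2$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Reflection groups of totally geodesic surfaces}\label{sec:reflection}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we assume $\rho=2$ and $r<d$, so that $r\geq2$. Now
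$Y=\bP^1$, and the elements of $Q_V$ correspond to linear forms $p$ on $\bP^1$.
We fix a generic $q\in Q_V$ and let $y_*$ be the zero of its linear form. The
local monodromy of $\bV$ at $y_*$ is $-1$, and $\vom$ vanishes there to order
exactly $1/2$.

Let $y_1,\dots,y_s$ be the other points with nontrivial local monodromy. Denote
their monodromies by $\gamma_1,\dots,\gamma_s$, so that
$\gamma_1\cdots\gamma_s=-1$. Put $\delta_i=\rank(1-\gamma_i)$, and let $j$ be
the inclusion of the complement of $y_*,y_1,\dots,y_s$. The group
$H^1(\bP^1,j_*\bV)$ is a real Hodge substructure of $H^1(\wC,\bC)$. By
Proposition~\ref{prop:key}\,(iii) it has dimension four. Its dimension is also
$\sum\delta_i+r-2r$ by the Euler characteristic formula. Therefore
\begin{equation}\label{eq:drop}
\delta_1+\dots+\delta_s=r+4.
\end{equation}

\subsection{Zeros and periods}

\begin{lemma}\label{le:zeros}
Let $\xi\in\wC$ be a zero of $\omega$ or a point over a marked point, and
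suppose that $\xi$ does not lie over $y_*$. Let $\gamma$ be the local monodromy
at the image of $\xi$, and let $\ell\in\Phi$ be a sheet through $\xi$. Then
$\ell$ is orthogonal to the fixed space $E^\gamma$. In particular,
$\gamma\neq1$.
\end{lemma}

\begin{proof}
If $\iota\xi=\xi$, a power of $\gamma$ sends $\ell$ to $-\ell$, and the claim
follows. This includes the marked points, which are poles of $q$. Otherwise,
let $\beta$ be an anti-invariant form whose only poles are simple poles at
$\xi$ and $\iota\xi$. Since $\omega$ vanishes at these points,
$\beta\omega\in Q(C)$. So $\beta_\bV$ is holomorphic, by
Proposition~\ref{prop:key}\,(i) and (iii). By \eqref{eq:projection}, its
residue is a nonzero multiple of the average of the vectors $\gamma^k\ell$.
This average is the projection of $\ell$ to $E^\gamma$.
\end{proof}

We will apply the next lemma to two different local systems, so we state it
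with its own notation.

\begin{lemma}\label{le:periods}
Consider a local system on $\bP^1\setminus\{w_0,\dots,w_k\}$ with finite
monodromy in $\mathrm O(E)$, no invariants, and local monodromies
$g_0,\dots,g_k$. Let $X\to\bP^1$ be the cover given by an invariant finite set
of vectors $\ell\in E$. Let $\vom$ be a holomorphic form with values in the
local system, and let $\omega=\langle\ell,\vom\rangle$ be the induced form on
$X$. Let $\Sigma\subset X$ consist of the fiber over $w_0$ and of some points
over $w_1,\dots,w_k$. Assume that $\ell\perp E^{g_i}$ at each point of $\Sigma$
over $w_i$ with $i\geq1$.

Then the class of $\omega$ in $H^1(X,\Sigma;\bC)$ lies in a subspace of
dimension at most
\[
\sum_{i=1}^k\rank(1-g_i)-\dim E.
\]
This subspace is defined over $\bR$ and depends only on the topological data.
It is defined over $\bQ$ if the representation, its scalar product and the
vectors $\ell$ are.
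\end{lemma}

\begin{proof}
The multivalued function $I=\int_{w_0}\vom$ has linear monodromy at $w_0$. At
$w_i$ it has an affine monodromy $e\mapsto g_ie+b_i$, which fixes the limit
$I(w_i)$. Hence $b_i$ lies in the image of $1-g_i$, and $b_i$ determines
$I(w_i)$ modulo $E^{g_i}\otimes\bC$. By the assumption on $\Sigma$, the value
of any branch of $\langle\ell,I\rangle$ at a point of $\Sigma$ is a linear
function of $(b_1,\dots,b_k)$. The relative periods are differences of such
values.

The relation in the fundamental group reads
$\sum_i g_1\cdots g_{i-1}b_i=0$. As the $b_i$ vary, the left-hand side ranges
over the sum of the images of the $1-g_i$. This sum is all of $E\otimes\bC$,
because there are no invariants. So the relation imposes $\dim E$ conditions.
\end{proof}

\begin{prop}\label{prop:reflections}
Every $\gamma_i$ is a reflection, and $s=r+4$. The form $\omega$ has no zeros
outside the fiber over $y_*$.
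\end{prop}

\begin{proof}
Let $q_i\in Q_V$ correspond to a linear form that vanishes at $y_i$. As $C$
moves and $q_i$ is rescaled, the pairs $(C,q_i)$ form a family of dimension
three. We may assume that it lies in a single stratum.

The local system of $q_i$ is irreducible of rank $r\geq2$, so it has no
invariants. Over $y_*$, the differential $q_i$ has no zeros. Away from $y_i$
and $y_*$, the ratio $q_i/q$ is a unit, so the local monodromies and the zeros
are the same as for $q$. By Lemma~\ref{le:zeros}, we can apply
Lemma~\ref{le:periods} with $w_0=y_i$ and with $\Sigma$ containing all zeros
and marked points. By \eqref{eq:drop}, the periods of the family lie in a space
of dimension at most $(r+4-\delta_i)-r=4-\delta_i$. Now (A1) gives
$3\leq4-\delta_i$. Hence $\delta_i=1$ and $s=r+4$.

Let $\alpha$ be a root of $\gamma_i$, and let $w$ be a local coordinate at
$y_i$. Then
\begin{equation}\label{eq:localform}
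\vom=\bigl(w^{-1/2}a(w)\,\alpha+b(w)\bigr)\,dw,
\end{equation}
with $a$ and $b$ holomorphic and $b\perp\alpha$. By Lemma~\ref{le:zeros}, a
zero of $\omega$ outside the fiber over $y_*$ lies over some $y_i$, on a sheet
$\ell$ parallel to $\alpha$. Such a zero forces $a(0)=0$. Then $\omega$
vanishes at every ramification point over $y_i$, that is, on every sheet that
is not orthogonal to $\alpha$. By Lemma~\ref{le:zeros} again, all these sheets
are parallel to $\ell$. Since $W$ is transitive on $\Phi$, any two vectors of
$\Phi$ are parallel or orthogonal. This gives $d=r$, which we have excluded.
\end{proof}

\subsection{Counting zeros}
We now know that $W$ is an irreducible finite reflection group of rank $r$ that
contains $-1$. Let $c_i$ be the conjugacy class of $\gamma_i$. For a nonzero
$\ell\in E$ with stabilizer $W_\ell$, define
\[
\fix(\ell)=\sum_{i=1}^{r+4}\frac{|c_i\cap W_\ell|}{|c_i|}.
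\]

\begin{lemma}\label{le:count}
We have $\fix(\ell)\leq r-1$ for every nonzero $\ell\in E$, with equality for
$\ell\in\Phi$.
\end{lemma}

\begin{proof}
The values of $\vom$ span $E\otimes\bC$. So
$\prod_{g\in W}\langle g\ell,\vom\rangle$ is a nonzero meromorphic section of
$K_{\bP^1}^{\otimes|W|}$, and its divisor has degree $-2|W|$. Each factor has
order at least $1/2$ at $y_*$. By \eqref{eq:localform}, its order at $y_i$ is
at least $0$ if $\gamma_i$ fixes $g\ell$, and at least $-1/2$ otherwise. There
are no other poles. The proportion of $g\in W$ for which $\gamma_i$ fixes
$g\ell$ is $|c_i\cap W_\ell|/|c_i|$. Therefore
\[
-2\;\geq\;\tfrac12-\tfrac12\bigl(r+4-\fix(\ell)\bigr),
\]
which is the inequality. For $\ell\in\Phi$, all these orders are exact and
there are no further zeros, by Proposition~\ref{prop:reflections}.
\end{proof}

\begin{prop}\label{prop:list}
Up to similarity, one of the following holds.
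\begin{itemize}
\item[(a)] $W=I_2(2k)$ is dihedral of order $4k$, with $k\in\{3,4,5\}$. The
orbit $\Phi$ consists of $2k$ vectors on the mirrors of one conjugacy class,
and exactly $k$ of the six $\gamma_i$ belong to that class.
\item[(b)] $W=F_4$, and $\Phi$ is the set of $24$ short roots. Exactly four of
the eight $\gamma_i$ are reflections in short roots.
\end{itemize}
\end{prop}

\begin{proof}
The $\gamma_i$ generate $W$, so every conjugacy class of reflections occurs
among them. Stabilizers of vectors are parabolic subgroups, and these are
generated by reflections. Hence $\fix(\ell)$ increases strictly with $W_\ell$.
By Lemma~\ref{le:count}, the maximum of $\fix$ is $r-1$, and the vectors of
$\Phi$ have maximal parabolic stabilizers. We go through the irreducible
reflection groups of rank at least two that contain $-1$.

For $B_r$ and $D_r$ with $r\geq3$, the stabilizer of a coordinate vector
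contains at least the fraction $(r-2)/r$ of each class of reflections. Then
$\fix\geq(r+4)(r-2)/r>r-1$, which is impossible.

The groups $E_7$, $E_8$, $H_3$, $H_4$ have a single class of reflections, of
size $63$, $120$, $15$, $60$. The parabolic subgroups with the most
reflections are $E_6$, $E_7$, $I_2(5)$, $H_3$. So the maxima of $\fix$ are
\[
11\cdot\tfrac{36}{63}>6,\qquad 12\cdot\tfrac{63}{120}<7,\qquad
7\cdot\tfrac{5}{15}>2,\qquad 8\cdot\tfrac{15}{60}<3.
\]
None of them equals $r-1$.

The group $F_4$ has two classes of size $12$. Let $a$ and $b$ be the numbers
of $\gamma_i$ in these classes, so $a+b=8$. The two kinds of roots give the
values $(6a+3b)/12$ and $(3a+6b)/12$. These add up to $6$ and are at most $3$,
so $a=b=4$. The remaining maximal parabolic subgroups, of type
$A_2\times A_1$, give $4/3$. Hence $\Phi$ consists of multiples of the roots of
one kind. A similarity normalizing $W$ exchanges the two kinds.

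The group $I_2(2k)$ has two classes of size $k$, with $a+b=6$. The vectors on
the mirrors give the values $a/k$ and $b/k$. Up to symmetry we get
$a=k\geq b\geq1$, so $k\in\{3,4,5\}$.
\end{proof}

The differential $q$ has $d$ simple zeros. It has one simple pole for each
$\gamma_i$ with a root in $\Phi$, and no other zeros or poles. The relation
$4g-4=d-n$ then gives the following table.
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
W&I_2(6)&I_2(8)&I_2(10)&F_4\\ \hline
d&3&4&5&12\\
(g,n)&(1,3)&(1,4)&(2,1)&(3,4)
\end{array}
\end{equation}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Equations for the four types}\label{sec:equations}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We keep the assumptions of Section~\ref{sec:reflection} and show that each type
occurs in at most one family. Let $\Delta$ be a binary form with simple zeros
at $y_1,\dots,y_{r+4}$, and define $x$ by
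\begin{equation}\label{eq:x}
\vom=x\,\sqrt{p/\Delta}\;dy.
\end{equation}
Then $x$ is a bounded multivalued section of $E\otimes\cO((r-1)/2)$. Its
monodromy agrees with that of $\vom$ up to sign. It determines the curve $C$
and the pencil $Q_V$, through $q=p\,\langle\ell,x\rangle^2dy^2/\Delta$. By
Proposition~\ref{prop:reflections} and \eqref{eq:localform}, it has the
following property.
\begin{itemize}
\item[($*$)] The value of $x$ at $y_i$ is a nonzero multiple of a root of
$\gamma_i$. For $\ell\in\Phi$, the function $\langle\ell,x\rangle$ vanishes to
order exactly $1/2$ at $y_i$ if $\gamma_i$ fixes $\ell$. It has no other zeros.
\end{itemize}

\subsection{The dihedral types}\label{sec:dihedral}
Here we recover the dihedral description of \cite{EMMW}. Choose isotropic
coordinates $x_\pm$ on $E\otimes\bC$ such that the product of the
$\langle\ell,x\rangle$ over $\Phi/\pm1$ is proportional to $x_+^k+x_-^k$. The
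corresponding product for the other class of mirrors is $x_+^k-x_-^k$. Write
$\Delta=\Delta_1\Delta_2$, where $\Delta_1$ vanishes at the $k$ points whose
monodromy fixes a vector of $\Phi$.

The invariant $c=x_+x_-$ is a linear form on $\bP^1$, and the squares
$(x_+^k\pm x_-^k)^2$ are forms of degree $k$. By ($*$), we can normalize
$\Delta_1=(x_+^k+x_-^k)^2$. By \eqref{eq:localform}, the form
$(x_+^k-x_-^k)^2$ vanishes to odd order exactly at the zeros of $\Delta_2$. So
it equals $b^2\Delta_2$ for a form $b$ of degree $k-3$. Hence
\[
\Delta_1=4c^k+b^2\Delta_2,\qquad
x_\pm^k=\tfrac12\bigl(\sqrt{\Delta_1}\pm b\sqrt{\Delta_2}\bigr),\qquad
x_+x_-=c.
\]
Thus $(C,Q_V)$ is determined by $(c,b,\Delta_2)$, which lies in a vector space
of dimension $2+(k-2)+(7-k)=7$. The group $\mathrm{GL}_2(\bC)$ and the
rescalings $(b,\Delta_2)\mapsto(\lambda b,\lambda^{-2}\Delta_2)$ preserve
$(C,Q_V)$. Together they act with finite stabilizers when $\Delta$ has distinct
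zeros. So the pairs $(C,Q_V)$ of type $I_2(2k)$ lie in a single irreducible
family of dimension at most two.

\subsection{The type $F_4$}\label{sec:F4eq}
Take $E=\bR^4$, and let $\Phi$ consist of the eight signed coordinate vectors
and the sixteen vectors $\frac12(\pm1,\pm1,\pm1,\pm1)$. This set is the union
of three orthonormal frames, each taken together with its negative. The group
$W$ permutes the frames through the full symmetric group. A reflection in a
vector of $\Phi$ preserves the frame of that vector and exchanges the other
two. Every other reflection acts on each frame as a signed transposition.

For $x\in\bC^4$ and a frame, let $x_1,\dots,x_4$ be the coordinates of $x$ in
that frame, and put $t_i=x_i^2$. Let $\sigma_1,\dots,\sigma_4$ be the
elementary symmetric functions of the $t_i$, and put
$U=\sigma_2-\frac14\sigma_1^2$. Direct expansion gives the classical triality
relations:
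\begin{itemize}
\item[(T1)] The values of $\sigma_1$ and $\sigma_3-\frac16\sigma_1\sigma_2$ do
not depend on the frame.
\item[(T2)] The values $U'$ and $U''$ in the other two frames are
$-\frac12U\pm3x_1x_2x_3x_4$. Equivalently, $U+U'+U''=0$ and
$(U'-U'')^2=36\sigma_4$.
\end{itemize}

Write $\Delta=\Delta_1\Delta_2$, where $\Delta_1$ vanishes at the four points
whose monodromy is a reflection in a vector of $\Phi$. The frames form a
connected triple cover of the $y$-line, simply branched over the zeros of
$\Delta_1$. This cover is a rational curve, with coordinate $z$. Over each zero
of $\Delta_1$ it has one unramified point, which we call \emph{cocritical}. For
our section $x$, each $\sigma_k$ is a section of the pullback of $\cO(3k)$ to
the $z$-line.

We use ($*$). At a cocritical point, one $t_i$ is a unit and three have simple
zeros. Over a zero of $\Delta_2$, two $t_i$ are units with the same value and
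two have simple zeros. The $t_i$ have no other zeros. This gives:
\begin{itemize}
\item[(L1)] At the cocritical points, $\sigma_k$ vanishes to order at least
$k-1$.
\item[(L2)] The form $\Delta_2$ divides $U$ and $\sigma_3$, and $\Delta_2^2$
divides $\sigma_4$.
\item[(L3)] The quotient $\sigma_4/\Delta_2^2$ has triple zeros at the
cocritical points and no other zeros.
\end{itemize}

\begin{prop}\label{prop:F4eq}
Outside a family of dimension at most one, the solutions of
{\rm(T1)}, {\rm(T2)} and {\rm(L1)--(L3)} are given by \eqref{eq:data} and
\eqref{eq:sigma}, up to changes of coordinates and scaling. Conversely, these
formulas satisfy all five conditions for generic $(u,v)$. Here
$\Delta_1=y^3-1$ is regarded as a quartic form with a zero at infinity.
\end{prop}

\begin{proof}
\emph{The triple cover.} Place a zero of $\Delta_1$ at $y=\infty$, with
ramification point $z=\infty$ and cocritical point $z=0$. After affine changes
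of coordinates,
\[
y=\frac{z^3+az^2+2}{3z}
\]
for some $a\in\bC$. If $z,z',z''$ are the points of a fiber, then
$z'+z''=-a-z$ and $z'z''=-2/z$. Hence $(z'-z'')^2=\Lambda/z$, where
\[
\Lambda=z(z+a)^2+8=az^2+(a^2+3y)z+6.
\]
The zeros of $\Lambda$ are the other three cocritical points. So (L3) says that
$\sigma_4$ is a nonzero constant times $\Delta_2^2\Lambda^3/z$.

Write $U=\Delta_2G$ and $G=g_0+g_1z+g_2z^2$ with $g_i\in\bC(y)$. By (T2),
\[
g_1-g_2(a+z)=\frac{G(z')-G(z'')}{z'-z''}=\kappa\Lambda
\]
for a constant $\kappa\neq0$. Comparing the coefficients of $z^2$ over $\bC(y)$
gives $a=0$. So the finite branch points are the zeros of $y^3-1$. We rescale
$\Delta_2$ so that $\kappa=-1/3$. Then $g_1=-2$ and $g_2=y$. The trace of $G$
vanishes by (T2), which gives $g_0=-2y^2$. Thus $G=\varphi-2y^2$, and we obtain
the formulas for $\sigma_2$ and $\sigma_4$ in \eqref{eq:sigma}.

\emph{The form $\sigma_3$.} By (T1) and (L2),
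\[
\sigma_3=\tfrac16\Delta_2(\sigma_1\varphi-R)
\]
for a polynomial $R(y)$. Near $z=0$ we have $\varphi=O(1/y)$, so (L1) at $z=0$
says that $\deg R\leq3$. At the other cocritical points we have $y^3=1$ and
$z=-2/y$, and there $\varphi=8y^2$ and $d\varphi/dy=8y$. So $\varphi$ agrees
with $\frac83y^2(4-y^3)$ modulo $(y^3-1)^2$ on these branches. Hence (L1) at
these points becomes
\[
R\equiv\tfrac83y^2(4-y^3)\,\sigma_1\pmod{(y^3-1)^2}.
\]
Write $\sigma_1=p_0+p_1y+p_2y^2+p_3y^3$. The right-hand side reduces to
\[
\tfrac83\Bigl((p_1+p_2y)(1+2y^3)
+y^2\bigl(3(p_0+p_3)+(2p_3-p_0)(y^3-1)\bigr)\Bigr).
\]
This has degree at most three if and only if $p_2=0$ and $p_0=2p_3$. If
$p_3\neq0$, we rescale $x$ so that $p_3=1$, and put $p_1=-3u$. This gives the
formulas for $\sigma_1$ and $\sigma_3$.

\emph{The form $\Delta_2$.} It remains to impose that
$\sigma_2=\frac14\sigma_1^2+\Delta_2G$ vanishes at the cocritical points. Near
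$z=0$ we have $G\sim-2y^2$, so the leading coefficient of $\Delta_2$ is $1/8$.
Where $y^3=1$, we have $G=6y^2$ and $\sigma_1=3(1-uy)$, so
$8\Delta_2=-3y(1-uy)^2$. These four conditions determine $\Delta_2$ up to
adding a multiple of $\Delta_1$, and they give \eqref{eq:data}.

If $p_3=0$, then $\sigma_1=p_1y$, and $\Delta_2$ is again determined by $p_1$
up to a multiple of $\Delta_1$. Modulo scaling this leaves one parameter. Every
step above is reversible, which gives the converse.
\end{proof}

We can now finish the classification.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pass to the primitive model of Section~\ref{sec:primitive}. If $\dim V\geq3$,
then Proposition~\ref{prop:three} and \eqref{eq:trivial} prove (i).

Let $\dim V=2$. By \eqref{eq:trivial} we may assume $r<d$. Then the primitive
model has one of the four types of Proposition~\ref{prop:list}. It moves in a
family of dimension two. By Section~\ref{sec:dihedral} and
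Proposition~\ref{prop:F4eq}, this family is dense in a single irreducible
family of pairs $(C,Q_V)$ that depends only on the type. So any two surfaces of
the same type have the same primitive models.

Each type is realized by a primitive totally geodesic surface. The three
surfaces of \cite{MMW,EMMW} are primitive and lie in $\cM_{1,3}$, $\cM_{1,4}$
and $\cM_{2,1}$, so by \eqref{eq:table} they realize the three dihedral types.
The type $F_4$ is realized by Theorem~\ref{thm:F4}, whose proof does not use
the present theorem. Hence $V$ is a cover of one of these four surfaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:principal}]
All zeros have odd order, so $\cN$ has REL zero. Let $\rho$ be its rank. By
(A3), its tangent space at $(C,q)$ contains a $\rho$-dimensional space of
anti-invariant holomorphic forms $\beta$. Each of them is tangent to the path
$q+2\epsilon\beta\omega$, along which $C$ is constant. So the fibers of
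$\cN\to\cM_{g,n}$ have dimension at least $\rho$. Now apply
Lemma~\ref{le:criterion} and Theorem~\ref{thm:main}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The surface of type $F_4$}\label{sec:example}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we start from the formulas \eqref{eq:data} and
\eqref{eq:sigma}, with $(u,v)$ generic. The form $\Delta=\Delta_1\Delta_2$ then
has eight distinct zeros on $\bP^1$, and the cubic form $\sigma_1$ vanishes at
none of them. One sees this already for $u=0$ and generic $v$.

\subsection{The monodromy}
Choose a local branch of $z$, and a local section $x=(x_1,\dots,x_4)$ whose
squared coordinates $t_i$ are the roots of \eqref{eq:quartic}. By
Proposition~\ref{prop:F4eq} and the triality relations, the other two frames
give the quartics for the other two branches of $z$. The group $F_4$ permutes
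the frames arbitrarily and contains all signed permutations. So the unordered
triple of quartics determines $x$ up to $F_4$, and $x$ continues to a
multivalued section with monodromy in $F_4$.

The essential point is that the $t_i$ collide no more often than they are
forced to.

\begin{lemma}\label{le:disc}
The discriminant $D=\prod_{i<j}(t_i-t_j)^2$ of \eqref{eq:quartic} is a nonzero
constant times $\Delta_1^6\Delta_2^3$.
\end{lemma}

\begin{proof}
The discriminant is the product of the $(x_i\pm x_j)^2$ over the long roots up
to sign. It is therefore $F_4$-invariant, and it is a form of degree $36$
in~$y$.

Let $w$ be a local coordinate at a zero of $\Delta_1$, and use the cocritical
branch of $z$. By (L1), three of the $t_i$ are $O(w)$. So $D$ vanishes to order
at least six. At a zero of $\Delta_2$, the quartic reduces to
$t^2(t-\sigma_1/2)^2$ by (L2). The two small roots are $O(w)$, again by (L2).
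The squared difference of the other two is holomorphic and vanishes. So $D$
vanishes to order at least three. Since $4\cdot6+4\cdot3=36$, the form $D$ is a
constant multiple of $\Delta_1^6\Delta_2^3$.

To see that the constant is nonzero for generic $(u,v)$, take $u=0$ and $y=0$,
so that $z^3=-2$. With $\epsilon=vz/8$, the quartic becomes
\[
t^4-2t^3+(1+2\epsilon)t^2-\tfrac23\epsilon t-\tfrac13\epsilon^2.
\]
For small $\epsilon\neq0$, its roots are $\epsilon+O(\epsilon^2)$,
$-\epsilon/3+O(\epsilon^2)$ and $1\pm\sqrt{-4\epsilon/3}+O(\epsilon)$. They
are distinct.
\end{proof}

Let $p$ be a generic linear form with zero $y_*$, and define $\vom$ by
\eqref{eq:x}. Let $\bV$ be the rank four local system in which it takes values,
and let $W\subset F_4$ be its monodromy group.

\begin{lemma}\label{le:monodromy}
The form $\vom$ is holomorphic. Its local monodromy is a reflection in a short
root at each zero of $\Delta_1$, a reflection in a long root at each zero of
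$\Delta_2$, $-1$ at $y_*$, and trivial elsewhere. On the cover given by $\Phi$,
the form $\omega=\langle\ell,\vom\rangle$ vanishes only over $y_*$. Moreover,
$W=F_4$, and the holomorphic $\bV$-valued forms are exactly the forms
$(p'/p)\,\vom$ with $\deg p'\leq1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{le:disc} and (L3), the $t_i$ are distinct and nonzero away from
the zeros of $\Delta$. The same two statements show that the orders of
vanishing in the proof of Lemma~\ref{le:disc} are exact.

Consider a zero of $\Delta_1$, on the cocritical branch. After reordering,
$t_1$ is a unit, and the $t_i/w$ for $i\geq2$ have distinct nonzero values at
$w=0$. So these functions are holomorphic in $w$. Thus $\vom$ has the form
\eqref{eq:localform}, with $\alpha=(1,0,0,0)$ and $a(0)\neq0$.

At a zero of $\Delta_2$, the functions $t_3/w$ and $t_4/w$ are holomorphic
units for the same reason. After a change of sign,
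$x_{1,2}=a(w)\pm\sqrt w\,b(w)$, with $a$ and $b$ holomorphic units. So $\vom$
again has the form \eqref{eq:localform}, now with $\alpha=(1,1,0,0)$.

In both cases, $\omega$ is nonzero at the ramification points, because
$a(0)\neq0$. The sheets fixed by the reflection are the coordinate vectors on
which $x$ vanishes, in the relevant frames. There $x$ vanishes to order exactly
$1/2$, so $\omega$ is nonzero as well. This proves the first three assertions.

The local system has no invariants, since $-1\in W$. So $H^1(\bP^1,j_*\bV)$ has
dimension $8+4-8=4$, and the holomorphic $\bV$-valued forms have dimension two.
They are therefore the forms $(p'/p)\,\vom$.

Suppose that $\bR^4=E_1\oplus E_2$ is a $W$-invariant orthogonal decomposition
with both summands nonzero. The two components of $\vom$ are holomorphic, hence
multiples of $\vom$. So one of them, say the second, vanishes. The product of
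our eight reflections is $-1$, so one of their roots lies in $E_2$. Then $x$
lies on a mirror of $F_4$, which contradicts $D\sigma_4\neq0$. Hence $W$ is an
irreducible reflection subgroup of $F_4$ that contains $-1$. The proof of the
inequality in Lemma~\ref{le:count} applies to $\vom$ without change. As in
Proposition~\ref{prop:list}, it excludes the types $B_4$ and $D_4$. So $W=F_4$.
\end{proof}

\subsection{The affine invariant submanifold}

\begin{proof}[Proof of Theorem~\ref{thm:F4}]
The group $W=F_4$ is transitive on $\Phi$. So \eqref{eq:quartic} defines a
connected curve $C$ of degree $12$ over the $y$-line. The cover given by $\Phi$
is the canonical double cover $\wC$ of the differential \eqref{eq:pencil}. By
Lemma~\ref{le:monodromy}, $q$ has twelve simple zeros over $y_*$ and one simple
pole over each zero of $\Delta_1$. It has no other zeros or poles. Hence $C$
has genus three and $\wC$ has genus~$13$.

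We claim that the map $(u,v,p)\mapsto(C,q)$ has finite generic fibers. The
subspace $A=H^1(\bP^1,j_*\bV)$ of $H^1(\wC,\bC)$ is flat over the parameter
space. Along a path on which $(C,q)$ is constant, $A^{1,0}$ is therefore
constant. By Lemma~\ref{le:monodromy}, the map $C\to\bP^1$ is the ratio of two
elements of $A^{1,0}$. So its branch points are constant up to M\"obius
transformations. The form $\Delta_1$ is fixed and has a finite stabilizer, and
$\Delta_2$ determines $(u,v)$. So $(u,v)$ is constant along the path, and then
so is~$p$.

Thus the pairs $(C,q)$ are dense in an irreducible subvariety $\cN$ of
dimension four in the stratum $\mathcal Q(1^{12},-1^4)$. Apply
Lemma~\ref{le:periods} with $w_0=y_*$. Its hypothesis holds, because the zeros
lie over $y_*$ and the poles lie on sheets parallel to the roots. It shows that
the periods of the family lie in a subspace of dimension at most $8-4=4$,
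defined over $\bQ$. By (A1), $\cN$ is an affine invariant submanifold. Its
generic fiber over $\cM_{3,4}$ contains a dense subset of the two-dimensional
space \eqref{eq:pencil}. By Lemma~\ref{le:criterion}, its image is dense in a
totally geodesic surface $V_{F_4}$.

Finally, the values of $x$ span $\bC^4$, so the twelve branches of $t$ are
distinct. Hence $y$ and $q/dy^2$ generate the function field of $C$. If the
pencil is pulled back by a map $h$, both functions descend under $h$, so $h$
has degree one. Thus $V_{F_4}$ is primitive.
\end{proof}

\subsection{Teichm\"uller curves}

\begin{proof}[Proof of Corollary~\ref{cor:curves}]
Let $\cM\subset\Omega\cM_{13}(2^{12})$ be the closure of the locus of double
covers $(\wC,\omega)$. By the previous proof, it is an affine invariant
submanifold with tangent space $A$. So it has rank two and REL zero, and it is
defined over $\bQ$. A submanifold with these three properties contains a dense
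set of Teichm\"uller curves with real quadratic trace field (see \cite{MMW} and
\cite{EFW}). Their surfaces do not cover tori.

The surfaces in the stratum that properly cover a translation surface of genus
at least two form a closed invariant set. If this set contained $\cM$, then
near a generic point $A$ would be pulled back under the covering. The functions
$y$ and $\omega/dy$ would then descend. This is impossible, since they generate
the function field of $\wC$. By (A2), the set meets $\cM$ in finitely many
proper affine invariant submanifolds. These have REL zero, hence dimension two,
so they are Teichm\"uller curves. All but finitely many of the Teichm\"uller
curves above are therefore primitive.
\end{proof}

\end{document}
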